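\documentclass{article}
\usepackage{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[title]{appendix}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\T}{\mathcal{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}

\title{The compressible Euler limit of DiPerna--Lions solutions in three dimensions from a generalised entropy density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Boltzmann equation has global solutions, due to DiPerna and Lions, for all initial data of finite mass, energy and entropy. Deriving the compressible Euler equations from these solutions is a long-standing problem, because the physical bounds do not control the energy flux. We obtain this limit for hard spheres on the three-dimensional torus, for well-prepared data and with no a priori hypothesis on the solutions. Let $\eps$ be the Knudsen number, and let $M$ be the local Maxwellian of a smooth Euler flow of any amplitude. If the initial entropy relative to $M$ is at most $\eps^{3+\kappa}$ for some $\kappa>0$, then the relative entropy of every DiPerna--Lions solution remains $O(\eps^2)$ for as long as the flow is smooth. The data may have vacuum, unbounded density and no moment beyond the energy. The proof uses a generalised entropy density as a hydrodynamic variable in place of the energy density. This entropy obeys the $H$-theorem up to a defect. We control the defect by the entropy production and a determinant of moments, and we control the determinant by compensated integrability. The case in which the initial relative entropy tends to zero more slowly remains open.
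\end{abstract}

\section{Introduction}\label{sec:intro}

A dilute gas of hard spheres can be modelled at two levels. At the kinetic level, its state is a \emph{distribution function} $f(t,q,p)\geq0$ of position $q\in\mathbb{T}^3$ and momentum $p\in\mathbb{R}^3$, which solves the \emph{Boltzmann equation}
\begin{align}\label{Boltzmann}
\T f=\frac1\eps Q(f),\qquad \T=\partial_t+p\cdot\nabla_q .
\end{align}
Here $Q$ is the collision operator and $\eps$ is the Knudsen number. At the fluid level, its state consists of a density $\bar\rho$, a velocity $U$ and a temperature $\Theta$, which solve the \emph{compressible Euler equations}
\begin{align}\label{Euler}
\begin{gathered}
\partial_t\bar\rho+\nabla\cdot(\bar\rho U)=0,\qquad
\bar\rho(\partial_t+U\cdot\nabla)U+\nabla(\bar\rho\Theta)=0,\\
(\partial_t+U\cdot\nabla)\Theta+\tfrac23\Theta\,\nabla\cdot U=0 .
\end{gathered}
\end{align}
As $\eps\to0$ one expects $f$ to approach the \emph{local Maxwellian}
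\begin{align}\label{Maxwellian}
M=\frac{\bar\rho}{(2\pi\Theta)^{3/2}}\exp\left(-\frac{|p-U|^2}{2\Theta}\right).
\end{align}

This is classical for solutions with pointwise Gaussian bounds \cite{Nishida,Caflisch,UkaiAsano,GJJ}. One would like to prove it for the solutions of DiPerna and Lions \cite{DL89}, which exist for all data of finite mass, energy and entropy. The natural tool is the entropy of $f$ relative to $M$. Its time derivative contains the energy flux $\int dp\,p|p|^2f$, which these solutions are not known to possess, and which the relative entropy would not control in any case. This obstruction is described in \cite{SRbook}, chapter 6.

Our starting point is an observation of Chong \cite{Chong}. The mass and momentum densities, together with \emph{generalised entropy densities} $\int dp\,y(f)$, are closed under the kinetic Poisson bracket, whereas the energy density generates moments of all orders. One should therefore use an entropy density as the fifth hydrodynamic variable, and let the energy appear only through its total. We build a stability functional on this principle. The freedom in the choice of $y$ is essential. We truncate the Boltzmann entropy where $f$ exceeds a hot global Maxwellian, so that its flux is bounded.

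Our main result, Proposition \ref{prop:main} in section \textbf{\ref{subsec:main}}, states that for every smooth Euler flow, every $\kappa>0$, all small $\eps$ and every DiPerna--Lions solution, the relative entropy $\HH$ satisfies
\begin{align}
\HH(f|M)(0)\leq\eps^{3+\kappa}\quad\Longrightarrow\quad\sup_{0\leq t\leq T}\HH(f|M)(t)\leq C\eps^2 .
\end{align}
Nothing else is assumed about the data or the solution. The scale $\eps^3$ is the volume of a cube whose side is one mean free path. We do not reach data whose relative entropy is merely $o(1)$. Earlier work is compared with ours in section \textbf{\ref{subsec:other}}.

The functional is constructed in section \textbf{\ref{sec:functional}}. The truncation introduces a defect in the $H$-theorem, which carries the large factor $1/\eps$. In section \textbf{\ref{sec:pointwise}} we bound this defect, at each position and for an arbitrary distribution function, by a small fraction of the entropy production plus the cube root of a determinant of moments. In section \textbf{\ref{sec:proof}} we use an inequality of Serre \cite{Serre} to show that the space-time integral of the second term is superlinear in the relative entropy, which closes the estimate.

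\section{Collisions, weak solutions and compensated integrability}\label{sec:prelim}

This section fixes the notation and states the results that we use from the literature. We write $\jp{p}=(1+|p|^2)^{1/2}$. Constants $C$, $c$, and those implied by $\lesssim$, never depend on $\eps$ or $f$.

\subsection{Basic definitions}

For $p,p_*\in\mathbb{R}^3$ and $\sigma\in\mathbb{S}^2$, put $z=p-p_*$ and
\begin{align*}
p'=\tfrac12(p+p_*+|z|\sigma),\qquad p'_*=\tfrac12(p+p_*-|z|\sigma),\qquad d\mu=|z|\,d\sigma\,dp\,dp_* .
\end{align*}
We use the usual abbreviations $f_*=f(p_*)$, $f'=f(p')$, $f'_*=f(p'_*)$. The collision operator is $Q(f)=Q(f,f)$, where $Q(f,g)=\int d\sigma\,dp_*\,|z|(f'g'_*-fg_*)$. The measure $\mu$ is invariant under $p\leftrightarrow p_*$, under $p'\leftrightarrow p'_*$, and under the exchange of the two pairs. The last of these exchanges $\sigma$ with $z/|z|$. We set
\begin{align*}
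a=ff_*,\qquad a'=f'f'_*,\qquad \ee=(a-a')\log(a/a'),\qquad D=\tfrac14\int d\mu\,\ee ,
\end{align*}
so $D$ is the \emph{entropy production}. With $\Delta\psi=\psi'+\psi'_*-\psi-\psi_*$, we have
\begin{align}\label{sym}
\int dp\,Q(f)\psi=-\tfrac14\int d\mu\,(a'-a)\Delta\psi
\end{align}
whenever $\int d\mu\,|a'-a||\psi|<\infty$. The \emph{collision invariants} are the linear combinations of $1,p,|p|^2$. We will often use
\begin{align}\label{elem}
(\sqrt a-\sqrt{a'})^2\leq\ee,\qquad a\leq ka'+\frac{2\ee}{\log k}\quad(k\geq2).
\end{align}

For fixed $p,p_*$, each of $p'$ and $p'_*$ is uniformly distributed on a sphere of diameter $|z|$. Hence, if $B$ is a ball of radius $\ell$, $B'$ is a slab of width $\ell$, and $c>0$,
\begin{align}\label{sphere}
|z|\int d\sigma\,\one_B(p')\lesssim\frac{\ell^2}{|z|},\qquad
|z|\int d\sigma\,\one_{B'}(p')\lesssim\ell,\qquad
\jp{z}|z|\int d\sigma\,e^{-c|p'|^2}\lesssim1 .
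\end{align}

We need two classical facts on the linearised operator (\cite{Grad}; \cite{CIP}, chapter 7). Let $M$ be a Maxwellian, and let $\psi$ be the orthogonal projection of $u$ onto the collision invariants in $L^2(M\,dp)$. First,
\begin{align}\label{gap}
\int dp\,\jp{p}M(u-\psi)^2\lesssim\int d\mu\,MM_*(\Delta u)^2,
\end{align}
locally uniformly in the parameters of $M$. Second, the bilinear form $\int d\mu\,(M_*M'_*)^{1/2}g_1(p)g_2(p')$ defines a compact operator on $L^2(dp)$.

The \emph{relative entropy} is $\HH(f|g)=\int dq\,dp\,H(f|g)$, where $H(x|y)=x\log(x/y)-x+y$. For $\tau\in\mathbb{R}$ one has
\begin{gather}
(\sqrt x-\sqrt y)^2\leq H(x|y)\lesssim\big(1+\log_+(x/y)\big)(\sqrt x-\sqrt y)^2,\label{Hell}\\
\tau(x-y)\leq H(x|y)+y(e^\tau-1-\tau).\label{Young}
\end{gather}
Finally, we write $\rho=\int dp\,f$ and $n=\int dp\,\jp{p}f$.

\subsection{DiPerna--Lions solutions}\label{subsec:DL}

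Let $f^0\geq0$ satisfy $\int dq\,dp\,f^0(\jp{p}^2+|\log f^0|)<\infty$. The construction of DiPerna and Lions \cite{DL89,DL91}, as completed by Lions and Masmoudi \cite{LM}, gives a global renormalised solution $f$ of (\ref{Boltzmann}) with $f(0)=f^0$. It also gives a \emph{defect measure} $\mm_t$ on $\mathbb{T}^3$, with values in the positive semidefinite symmetric $3\times3$ matrices. They have the following properties (see also \cite{SRbook}, chapter 2).
\begin{enumerate}
\item[(i)] $f$ is weakly continuous in time with values in $L^1$, and $\int dq\,dp\,f(\jp{p}^2+|\log f|)$ is bounded. Along almost every characteristic, $f$ is absolutely continuous and solves (\ref{Boltzmann}).
\item[(ii)] In the sense of distributions,
\begin{align*}
\partial_t\int dp\,f+\nabla\cdot\int dp\,pf=0,\qquad
\partial_t\int dp\,pf+\nabla\cdot\Big(\int dp\,p\otimes p\,f+\mm_t\Big)=0 .
\end{align*}
\item[(iii)] $\int dq\,dp\,|p|^2f(t)+\tr\mm_t(\mathbb{T}^3)\leq\int dq\,dp\,|p|^2f^0$ for almost every $t$.
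\item[(iv)] $\int dq\,dp\,(f\log f)(t)+\eps^{-1}\int_0^tdt'\int dq\,D\leq\int dq\,dp\,f^0\log f^0$ for every $t$.
\end{enumerate}
By a \emph{DiPerna--Lions solution} we mean any $f\geq0$ that satisfies (i)--(iv) for some such $\mm$. No local balance of energy or entropy is required.

\subsection{Positive tensors with bounded divergence}

For $g(p)\geq0$, define the positive semidefinite $4\times4$ matrix
\begin{align*}
K[g]=\int dp\,(1,p)\otimes(1,p)\,g .
\end{align*}
A set of given measure in the unit ball cannot be concentrated near a plane. So for each $c>0$ there is $c'>0$ such that
\begin{align}\label{spread}
K[\one_E]\geq c'\,\mathrm{Id}\qquad\text{if }E\subset\{|p|\leq1\}\text{ and }|E|\geq c .
\end{align}

Let $\mathsf K$ be a compactly supported finite measure on $\mathbb{R}^4$ with values in the positive semidefinite symmetric $4\times4$ matrices, whose row-wise divergence is a finite measure. Let $K$ be an integrable symmetric matrix field with $0\leq K\leq\mathsf K$. Serre's \emph{compensated integrability} inequality \cite{Serre} states that
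\begin{align}\label{Serre}
\int_{\mathbb{R}^4}(\det K)^{1/3}\leq C\,\|\mathrm{Div}\,\mathsf K\|^{4/3},
\end{align}
where $\|\cdot\|$ is the total variation. This form follows from the inequality for smooth tensors by mollification, the monotonicity of the determinant, and Fatou's lemma.

\section{The compressible Euler limit}\label{sec:limit}

\subsection{Statement of the result}\label{subsec:main}

\begin{prop}\label{prop:main}
Let $(\bar\rho,U,\Theta)$ be a smooth solution of (\ref{Euler}) on $[0,T]\times\mathbb{T}^3$ with $\bar\rho,\Theta>0$, let $M$ be its local Maxwellian, and let $0<\kappa\leq1$. There are $C,\eps_0>0$ with the following property. Suppose that $\eps\leq\eps_0$ and
\begin{align}\label{data}
\HH(f^0|M(0))\leq\eps^{3+\kappa}.
\end{align}
Then every DiPerna--Lions solution of (\ref{Boltzmann}) with initial datum $f^0$ satisfies, for all $t\in[0,T]$,
\begin{align}\label{mainest}
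\HH(f(t)|M(t))\leq C\eps^2,\qquad\int dq\,dp\,\jp{p}^2|f(t)-M(t)|\leq C\eps .
\end{align}
More precisely, let $F$ be the corrected Maxwellian of Lemma \ref{lem:F}, which does not depend on $f^0$. Then for almost every $t\in[0,T]$,
\begin{align}\label{mainF}
\HH(f(t)|F(t))+\tr\mm_t(\mathbb{T}^3)\leq C\big(\HH(f^0|M(0))+\eps^4\big).
\end{align}
\end{prop}

In particular, the mass, momentum and energy densities of $f$ converge to those of the Euler flow in $L^\infty(0,T;L^1)$. Condition (\ref{data}) allows regions of vacuum, unbounded density and temperature, cold beams, and infinite moments of every order greater than two. The proof occupies sections \textbf{\ref{sec:functional}}--\textbf{\ref{sec:proof}}.

\subsection{Other approaches to the limit}\label{subsec:other}

Nishida \cite{Nishida} and Ukai and Asano \cite{UkaiAsano} proved the limit for analytic data. Caflisch \cite{Caflisch} and Guo, Jang and Jiang \cite{GJJ} used the Hilbert expansion, with a remainder that is bounded pointwise by a Gaussian. For recent work on Riemann solutions, which we do not treat, see \cite{CKK}. The weak--strong uniqueness argument of Lions \cite{Lions} identifies a DiPerna--Lions solution with a classical solution that has the same data. Its growth rate is of order $1/\eps$, so it tolerates only exponentially small changes of the data. For data of finite entropy, non-uniqueness has recently been announced \cite{OpenAI}. It therefore matters that Proposition \ref{prop:main} applies to every solution.

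The inviscid limits previously obtained from DiPerna--Lions solutions concern small fluctuations about a global Maxwellian; see the survey \cite{Golse}. They are the acoustic limit \cite{BGL00,JLM} and the incompressible Euler limit \cite{LM,SR03}. The extension of the latter in \cite{SR09} assumes a control of the tails of $f$. For the compressible limit, the moment argument of \cite{BGL91} assumes the local conservation laws and the convergence of the fluxes. The recent relative entropy estimate of Alves \cite{Alves} for the BGK model assumes smooth solutions with uniform bounds. We know of no published result that reaches (\ref{Euler}) in three dimensions from data that are only polynomially close to $M$ in relative entropy, without such hypotheses.

Several of our tools come from elsewhere. The relative entropy method is due to Dafermos \cite{Dafermos} and Yau \cite{Yau}. Weighting the entropy by the temperature is familiar in continuum thermodynamics \cite{Dafermos,FN}. Saint-Raymond \cite{SR09} used entropies relative to non-Maxwellian approximate solutions. The square-root relaxation estimate in section \textbf{\ref{subsec:near}} follows Golse and Saint-Raymond \cite{GSR}, and the isotropy argument in section \textbf{\ref{subsec:far}} is related to one of Cercignani \cite{Cercignani}. Serre \cite{Serre} applied (\ref{Serre}) to the moments of $f$ itself. We apply it to the deviation of $f$ from $F$.

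\section{A stability functional built from a generalised entropy}\label{sec:functional}

\subsection{The corrected Maxwellian}

Fix the Euler flow and $\kappa$, and define
\begin{gather*}
b=\frac1{16\max\Theta},\qquad s=\min\Big(\frac{\kappa}{16},\frac b4\Big),\qquad L^2=\frac{20}{b}\log\frac1\eps,\\
G(p)=e^{-b|p|^2},\qquad\omega(p)=\min\big(e^{s|p|^2},\eps^{-s}\big).
\end{gather*}
Then $M\lesssim G^4$ and $\omega',\omega'_*\leq\omega\omega_*$. For each fixed $k$,
\begin{align}\label{tail}
\jp{p}^k\lesssim\omega\quad\text{on }\{|p|\leq L\},\qquad\int_{|p|>L}dp\,e^{k\jp{p}}G\lesssim\eps^{10}.
\end{align}
Viscosity and heat conduction move $f$ away from $M$ by an amount $\eps^2$ in relative entropy, which exceeds the size allowed in (\ref{data}). We therefore compare $f$ with a better approximation.

\begin{lemma}\label{lem:F}
For small $\eps$ there is a function $F$, of class $C^1$ in $(t,q)$, with $F(0)=M(0)$, such that $F$ and its residual $\mathcal R=\T F-Q(F)/\eps$ satisfy
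\begin{align}\label{Fbounds}
|F/M-1|\lesssim\eps\omega,\qquad|\T F|\lesssim\jp{p}^3\omega M,\qquad|\mathcal R|\lesssim\vartheta M^{2/3},
\end{align}
where $\vartheta(t)=\eps^2+\eps e^{-ct/\eps}$.
\end{lemma}

This is a truncated Hilbert expansion with an initial layer; the proof is in appendix \textbf{\ref{app}}. For small $\eps$ it follows that $M/2\leq F\leq2M$ and
\begin{align}\label{Fcons}
\begin{gathered}
|F'F'_*-FF_*|\lesssim\eps\min(\omega\omega_*,\eps^{-s})MM_*,\\
|Q(F)|\lesssim\eps\jp{p}\omega M,\qquad|\mathcal R|\lesssim\jp{p}^3\omega M .
\end{gathered}
\end{align}
We use the notation
\begin{align*}
r=f/F,\qquad\gamma=\sqrt f-\sqrt F,\qquad\delta^2=\int dp\,\gamma^2,\qquad h=\int dp\,H(f|F)\geq\delta^2 .
\end{align*}

\subsection{An $H$-theorem with a defect}

Let $\A=AG^2$, which is a global Maxwellian hotter than $M$. The constant $A$ will be fixed in section \textbf{\ref{subsec:near}}. We always take it so large that $\A\geq20MG^{-2}$. Then $\log(f/F)\geq2+2b|p|^2$ wherever $f\geq\A$, and so
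\begin{align}\label{high}
\jp{p}^2f\lesssim H(f|F)\qquad\text{on }\{f\geq\A\}.
\end{align}
Write $\zeta=\log(f/\A)=\zeta_+-\zeta_-$ in terms of its positive and negative parts. If $D<\infty$, then $a$ and $a'$ vanish together almost everywhere. Any integrand with a factor $a'-a$ is taken to be zero where they vanish.

\begin{prop}\label{prop:H}
If $D$ and $n$ are finite, then
\begin{align}\label{integrable}
\int d\mu\,\one_{f\leq\A}\big(\jp{p}+\zeta_-\big)|a'-a|\lesssim D+n,
\end{align}
and
\begin{align}\label{Hdefect}
\int dp\,Q(f)\zeta_-\leq D+\Lambda,\qquad\text{where}\quad\Lambda=\int d\mu\,\one_{f>\A}\,a'\log_+\frac{f\A_*}{a'} .
\end{align}
\end{prop}

\begin{proof}
Put $k=\jp{p}+\zeta_-$. Where $a'\geq e^{k/2}a$, the integrand in (\ref{integrable}) is at most $2\ee$. Elsewhere it is at most $ke^{k/2}e^{-\zeta_-}\A f_*\lesssim e^{\jp{p}}\A f_*$. This proves (\ref{integrable}).

Since $\A\A_*=\A'\A'_*$, we have $\Delta\zeta=\log(a'/a)$. Thus (\ref{sym}) gives
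\begin{align*}
\int dp\,Q(f)\zeta_-=D-\frac12\int_{a'>a}d\mu\,(a'-a)\Delta(\zeta_+).
\end{align*}
Suppose that $a'>a$ and $\Delta(\zeta_+)<0$. At least one of $\zeta,\zeta_*$ is then positive. They cannot both be positive, since that would give $\Delta(\zeta_+)\geq\Delta\zeta>0$. If $\zeta>0\geq\zeta_*$, then
\begin{align*}
-\Delta(\zeta_+)\leq\zeta-\zeta'-\zeta'_*=\log(f\A_*/a').
\end{align*}
The remaining case is symmetric, and (\ref{Hdefect}) follows.
\end{proof}

\subsection{The functional and its evolution}

Define $W=(1/\Theta-4b)^{-1}$ and the constant $W_1=\max W$. The weight $W$ is chosen so that
\begin{align}\label{weight}
W\log(\A/M)=\tfrac12|p|^2-\frac W\Theta\,U\cdot p+\alpha(t,q)
\end{align}
for a smooth function $\alpha$. The coefficient of $|p|^2$ is independent of $t$ and $q$. With $\hat f=\min(f,\A)$, set
\begin{align}\label{Phi}
\Phi=W\,H(\hat f|F)+W\log(\A/M)\,(f-\hat f)+W_1\big(H(f|\A)-H(\hat f|\A)\big).
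\end{align}
As a function of $f$, $\Phi$ vanishes at $F$. Its derivative is $W\log(f/F)$ for $f<\A$, and $W\log(\A/M)+W_1\log(f/\A)$ for $f>\A$. Therefore
\begin{align}\label{equiv}
H(f|F)\lesssim\Phi\lesssim H(f|F).
\end{align}
The energy and the Boltzmann entropy of $f$ enter $\int dp\,\Phi$ with constant coefficients. Variable coefficients multiply only the mass density, the momentum density, the generalised entropy density $\int dp\,\hat f\log\hat f$, and moments of $\hat f$. This is why the next statement holds for every DiPerna--Lions solution.

\begin{prop}\label{prop:balance}
Let $\mathcal E(t)=\int dq\,dp\,\Phi+\frac12\tr\mm_t(\mathbb{T}^3)$. For almost every $t$,
\begin{align}\label{balance}
\mathcal E(t)\leq C\HH(f^0|F(0))+C\int_0^tdt'\,\mathcal E+\int_0^tdt'\int dq\,\big(\mathcal P+\mathcal C/\eps\big),
\end{align}
where
\begin{align}
\mathcal P&=\int dp\,\Big((\T W)H(\hat f|F)-W(\hat f/F-1)\T F\Big),\label{Pdef}\\
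\mathcal C&=-WD+W_1\Lambda-W\int_{f<\A}dp\,Q(f)\log(F/M).\label{Cdef}
\end{align}
\end{prop}

\begin{proof}
Write $\Phi=W_1H(f|\A)+W\log(\A/M)f+\Phi_0$. The remainder $\Phi_0$ depends on $f$ only through $\hat f$, and
\begin{align*}
\partial_f\Phi_0=(W_1-W)\zeta_--\one_{f<\A}W\log(F/M).
\end{align*}
By (iii), (iv) and conservation of mass, the quantity
\begin{align*}
W_1\HH(f|\A)+\frac12\int dq\,dp\,|p|^2f+\frac12\tr\mm_t(\mathbb{T}^3)+\frac{W_1}\eps\int_0^tdt'\int dq\,D
\end{align*}
is at most the initial value of its first two terms. We test (ii) against the affine part of (\ref{weight}). This produces the integral of $f\,\T(W\log(\A/M))$, and a defect term bounded by $C\int_0^tdt'\,\mathcal E$.

We apply the chain rule to $\Phi_0$ along characteristics. The singularity of $\partial_f\Phi_0$ at $f=0$ is handled by truncating $\zeta_-$ and using dominated convergence, since the right-hand side of (\ref{integrable}) is integrable in $(t,q)$.

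Now add the three relations. By (\ref{Hdefect}) and $0\leq W_1-W\leq W_1$, the collision terms are at most $\mathcal C/\eps$. The transport terms are obtained by applying $\T$ to the coefficients in (\ref{Phi}). They equal
\begin{align*}
\mathcal P+\int dp\,(f-\hat f)\,\T\big(W\log(\A/M)\big).
\end{align*}
By (\ref{weight}), the last factor is $O(\jp{p}^2)$, with no cubic term. The integral is therefore $O(h)$ by (\ref{high}), and (\ref{equiv}) completes the proof.
\end{proof}

\subsection{The moments of the deviation}

We measure the deviation of $f$ from $F$ by the non-negative function
\begin{align}\label{phidef}
\phi=F\chi(r),\qquad
\chi(r)=\begin{cases}|r-1|^3/3,&0\leq r\leq2,\\ r-5/3,&r\geq2,\end{cases}
\end{align}
and we put
\begin{align}
S=(\det K[\phi])^{1/3}.
\end{align}
We write $\dot\chi$ for the derivative of $\chi$ at $r$. Note that $\phi\lesssim\gamma^2$, that $|\phi-f|\leq2F$, and that $\dot\chi-1$ vanishes for $r\geq2$. We apply (ii) to $f$, and the chain rule to $\phi-f$. This shows that the positive tensor $\mathsf K=K[\phi]+\mathrm{diag}(0,\mm)$ has the space-time divergence
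\begin{align}\label{Sigma}
\Sigma=\int dp\,(1,p)\Big(\frac1\eps(\dot\chi-1)Q(f)+(\chi-r\dot\chi)\T F\Big).
\end{align}
By (\ref{integrable}), $\Sigma$ is integrable on $[0,T]\times\mathbb{T}^3$. Since $F|\chi-r\dot\chi|\lesssim\min(\gamma^2,F)$, the bounds (\ref{tail}) and (\ref{Fbounds}) give
\begin{align}\label{Sigma2}
\int dp\,\jp{p}\,|\chi-r\dot\chi|\,|\T F|\lesssim\eps^{-2s}h+\eps^{10}.
\end{align}

\section{Estimates at a fixed position}\label{sec:pointwise}

Throughout this section $(t,q)$ is fixed, and $f$ is any non-negative function of $p$ for which $h$ and $D$ are finite. Put $R=rr_*$ and $R'=r'r'_*$, and define the \emph{relative entropy production}
\begin{align}
d=\int d\mu\,MM_*(R-R')\log(R/R').
\end{align}

\begin{prop}\label{prop:pointwise}
One can choose $A$ and $\delta_0>0$ so that the following holds for all small $\eps$. Let $\mathcal D=d$ if $\delta\leq\delta_0$, and $\mathcal D=D$ if $\delta>\delta_0$. Then
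\begin{align}
\mathcal P+\mathcal C/\eps&\leq-c\,\mathcal D/\eps+C\big(S/\eps+h+\vartheta\delta+\eps^4\big),\label{point1}\\
|\Sigma|&\lesssim\eps^{-2s}\big((\mathcal D+S)/\eps+h\big)+\eps^4 .\label{point2}
\end{align}
\end{prop}

We prove the two cases in turn.

\subsection{The near Maxwellian regime}\label{subsec:near}

\begin{proof}[Proof of Proposition \ref{prop:pointwise} for $\delta\leq\delta_0$]
We take $\delta_0\leq1$, so that $\rho\lesssim1$.

\emph{Step 1: relaxation.} The constants in this step do not depend on $A$. Let $u=\gamma/\sqrt F=\sqrt r-1$. Then $\sqrt{R'}-\sqrt R=\Delta u+u'u'_*-uu_*$, so
\begin{align*}
\int d\mu\,MM_*(\Delta u)^2\lesssim d+\delta^2\int dp\,\jp{p}\gamma^2 .
\end{align*}
Let $\psi$ be as in (\ref{gap}), so that $|\psi|\lesssim\delta\jp{p}^2$. Put $\gamma_1=\gamma-\sqrt F\psi$ and $I=\int dp\,\jp{p}\gamma_1^2$, which is finite. Then $I\lesssim d+\delta^2(\delta^2+I)$. For small $\delta_0$ this gives $I\lesssim d+\delta^4$.

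We claim that $\delta^4\lesssim d+S$. Let $c_1\leq1/4$ be a small constant. If $I\geq c_1\delta^2$, then $\delta^2\lesssim d$ for small $\delta_0$. Otherwise $\sqrt F\psi$ has $L^2$-norm at least $\delta/2$. Since $\psi$ is a polynomial of degree at most two, $|\psi|\geq c_2\delta$ on a subset of the unit ball of measure $c_2$, where $c_2$ is independent of $c_1$. If $c_1$ is small enough, Chebyshev's inequality shows that $|u|\geq c_2\delta/2$ on half of this set. There $\phi\gtrsim\delta^3$, so (\ref{spread}) gives $S\gtrsim\delta^4$. This proves the claim.

Since $\min(\gamma^4/F,\gamma^2)\lesssim F\psi^4+\gamma_1^2$, we obtain
\begin{align}\label{relax}
I+\int dp\,\jp{p}\min(\gamma^4/F,\gamma^2)\lesssim d+S .
\end{align}
Let $g=f\one_{r>2}$. We have $g\leq f\dot\chi^2\lesssim\min(\gamma^4/F,\gamma^2)$ and $f|\dot\chi|\lesssim\gamma^2$. In particular $n\lesssim1+d+S$. Using $|z|\leq\jp{p}+\jp{p_*}$, we deduce that
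\begin{align}\label{far}
\int dp\,\jp{p}g+\int d\mu\,a\dot\chi^2\lesssim d+S,\qquad
\int d\mu\,a|\dot\chi|\lesssim\delta^2+d+S,\qquad\int dp\,g\lesssim\delta^2 .
\end{align}
The decomposition $\gamma=\sqrt F\psi+\gamma_1$, with $|f-F|\leq2\sqrt F|\gamma|+\gamma^2$, also gives
\begin{align}\label{weighted}
\begin{gathered}
\int dp\,\jp{p}\omega^2\gamma^2\lesssim\delta^2+\eps^{-2s}I,\\
\int dp\,\jp{p}\omega|f-F|\lesssim\delta+\eps^{-s}I,\qquad
\int dp\,\omega|f-F|\lesssim\delta+\eps^{-s}\min(I,1).
\end{gathered}
\end{align}

\emph{Step 2: the defect.} Let $Z=\{f>\A\}$, on which $f=g$. Consider first the collisions with $p\in Z$ and $r',r'_*\leq2$. For these, $a'\lesssim MM_*\lesssim A^{-2}f\A_*$. Since $x\log_+(y/x)\leq4x^{3/4}y^{1/4}$, their contribution to $\Lambda$ is at most
\begin{align*}
CA^{-3/2}\int d\mu\,g\A_*\leq CA^{-1/2}\int dp\,\jp{p}g ,
\end{align*}
with $C$ independent of $A$.

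For the other collisions we may assume by symmetry that $r'>2$, so that $a'\leq g'(g'_*+\A'_*)$. Since $x\log_+(y/x)\leq2\sqrt{xy}$, they contribute at most
\begin{align}\label{twoterms}
4\int d\mu\,(g\A_*g'g'_*)^{1/2}+4\int d\mu\,\one_Z(p)\,(\A_*\A'_*)^{1/2}(gg')^{1/2}.
\end{align}
For any $g_1,g_2\geq0$, the Cauchy--Schwarz inequality and the last bound in (\ref{sphere}) give
\begin{align}\label{trilinear}
\int d\mu\,\big(g_1G_*\,g_2(p')g_2(p'_*)\big)^{1/2}
&\leq\Big(\int d\mu\,\frac{g_1G_*^{1/2}}{\jp{z}}\Big)^{1/2}\Big(\int d\mu\,\jp{z}G_*^{1/2}g_2(p')g_2(p'_*)\Big)^{1/2}\nonumber\\
&\lesssim\|g_1\|_{L^1}^{1/2}\|g_2\|_{L^1}.
\end{align}
In the second factor we exchanged the primed and unprimed pairs. Hence the first term in (\ref{twoterms}) is at most $C(A)\,\delta\,\|g\|_{L^1}$.

The second term is at most $4\|\one_Z\mathcal K\|\,\|g\|_{L^1}$, where $\mathcal K$ is the compact operator on $L^2$ associated with $\A$ in section \textbf{\ref{sec:prelim}}. Since $\int_Zdp\,\A\leq\|g\|_{L^1}\lesssim\delta^2$, multiplication by $\one_Z$ tends strongly to zero along any sequence with $\delta\to0$. By compactness, $\|\one_Z\mathcal K\|\to0$ uniformly as $\delta\to0$.

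In view of (\ref{far}), we can now fix first $A$ large, and then $\delta_0$ small, so that
\begin{align}\label{Lambdasmall}
W_1\Lambda\leq\frac{\min W}{32}\,(d+S).
\end{align}
From here on, constants may depend on $A$ and $\delta_0$.

\emph{Step 3: proof of (\ref{point1}).} We use (\ref{sym}) and the identity
\begin{align*}
\Delta r=R'-R-(r'-1)(r'_*-1)+(r-1)(r_*-1).
\end{align*}
They give
\begin{align}\label{relid}
&-D-\int dp\,Q(f)\log\frac FM-\int dp\,(r-1)Q(F)=\frac12\int d\mu\,FF_*\Big(R\log\frac{R'}R-\Delta r\Big)\nonumber\\
&\qquad=-\frac12\int d\mu\,FF_*H(R|R')+\frac12\int d\mu\,(F'F'_*-FF_*)(r-1)(r_*-1).
\end{align}
All these integrals converge because $D$ and $n$ are finite. The first term on the last line is at most $-d/16$. By (\ref{Fcons}) and (\ref{weighted}), the second is at most
\begin{align*}
C\eps\Big(\int dp\,\jp{p}\omega|f-F|\Big)\Big(\int dp\,\omega|f-F|\Big)\lesssim\eps(\delta^2+\eps^{-2s}I).
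\end{align*}
Next, $a'\lesssim a+MM_*(\sqrt R-\sqrt{R'})^2$, and $\dot\chi=1$ where $f\geq\A$. So (\ref{far}) gives
\begin{align*}
\int_{f\geq\A}dp\,|Q(f)\log(F/M)|\lesssim\eps^{1-s}(d+S).
\end{align*}
Together with (\ref{relax}) and (\ref{Lambdasmall}), these bounds yield
\begin{align}\label{Cnear}
\frac{\mathcal C}\eps\leq\frac W\eps\int dp\,(r-1)Q(F)-\frac{Wd}{32\eps}+C\Big(\frac S\eps+h+\eps^{-2s}d\Big).
\end{align}

To estimate $\mathcal P$, put $\hat\gamma=\hat f^{1/2}-F^{1/2}$, so that $\hat\gamma^2\leq\min(\gamma^2,\A)$. By (\ref{Hell}), $H(\hat f|F)\lesssim\jp{p}^2\hat\gamma^2$. We substitute $\T F=Q(F)/\eps+\mathcal R$ in (\ref{Pdef}), and use $|\hat f-F|\leq2\sqrt F|\hat\gamma|+\hat\gamma^2$ and $f-\hat f\lesssim\gamma^2$. With (\ref{Fbounds}) and (\ref{Fcons}), we find
\begin{align*}
\mathcal P+\frac W\eps\int dp\,(r-1)Q(F)
&\lesssim\int dp\,\Big(\jp{p}^3\omega\hat\gamma^2+\jp{p}\omega\gamma^2+\vartheta M^{1/6}|\gamma|\Big)\\
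&\lesssim\delta^2+\eps^{-2s}I+\vartheta\delta+\eps^{10},
\end{align*}
where the last step uses (\ref{tail}) and (\ref{weighted}). Adding this to (\ref{Cnear}) proves (\ref{point1}), because $2s<1$.

\emph{Step 4: proof of (\ref{point2}).} By (\ref{sym}), the collision term of $\eps\Sigma$ is bounded by $\int d\mu\,|a'-a||\Xi|$, where
\begin{align*}
\Xi=\Delta\big((1,p)(\dot\chi-1)\big)=\Delta\big((1,p)\dot\chi\big).
\end{align*}
Call one of the four momenta in a collision \emph{low} if $r\leq2$ there. Only low momenta contribute to the first expression for $\Xi$.

Suppose that the largest low momentum has length greater than $L$. By symmetry, let it be $p_*$. Then $|\Xi|\lesssim\jp{p_*}$. If $R'\geq e^{\jp{p_*}}R$, the product $|a'-a||\Xi|$ is bounded by a multiple of the integrand of $d$. Otherwise it is at most $Ce^{2\jp{p_*}}fM_*$. By (\ref{tail}), these collisions contribute at most $C(d+\eps^{10}n)$.

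For all other collisions, $|\Xi|\lesssim L\max|\dot\chi|$, with the maximum taken over the four momenta. This follows from the second expression for $\Xi$ if all four are low, and from the first if they are not. Writing $a'-a=F'F'_*(R'-R)+(F'F'_*-FF_*)R$, we have
\begin{align*}
|a'-a||\dot\chi|\lesssim MM_*(\sqrt R-\sqrt{R'})^2+a\dot\chi^2+\eps^{1-s}a|\dot\chi| .
\end{align*}
By symmetry and (\ref{far}), these collisions contribute at most $CL(d+S+\eps^{1-s}h)$. Since $L\lesssim\eps^{-s}$ and $n\lesssim1+d+S$, the bound (\ref{point2}) now follows from (\ref{Sigma2}).
\end{proof}

\subsection{The regime far from the Maxwellian}\label{subsec:far}

When $\delta>\delta_0$, the density and the temperature of $f$ are arbitrary. All the error terms will be controlled by the single quantity
\begin{align}
J=\int d\mu\,\min\big(fG_*,(fG_*a')^{1/2}\big).
\end{align}

\begin{lemma}\label{lem:far}
For every $\tau>0$ there is a constant $C_\tau$ such that
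\begin{align}\label{farineq}
1+J\leq\tau D+C_\tau S\qquad\text{whenever }\delta>\delta_0 .
\end{align}
\end{lemma}

\begin{proof}
H\"older's inequality gives $\delta^2\lesssim(\int dp\,\phi)^{2/3}+\int dp\,\phi$. With $|\phi-f|\leq2F$, it follows that
\begin{align}\label{phimass}
\int dp\,\phi\geq c_0(1+\rho)
\end{align}
for a constant $c_0>0$.

\emph{Step 1: a geometric bound.} Let $B$ be a ball of radius $\ell\geq0$. For collisions with $p'$ or $p'_*$ in $B$, we bound the integrand of $J$ by $fG_*$ and use the first bound in (\ref{sphere}). For the others we use (\ref{trilinear}). This gives
\begin{align}\label{Jball}
J\lesssim\rho\ell^2+\rho^{1/2}\int_{B^c}dp\,f,\qquad\text{and in particular}\qquad J\lesssim\rho^{3/2}.
\end{align}

\emph{Step 2: the tails of a dense gas.} Suppose that $\rho>0$. Let $p_0$ minimise $\int dp\,|p-p_0|f$, and write the minimum as $\rho w$. The ball of radius $2w$ about $p_0$ contains mass at least $\rho/2$. Define
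\begin{align*}
N(\ell)=\int_{|p-p_0|>\ell}dp\,|p-p_0|f\leq\rho w .
\end{align*}
For $\ell\geq12w$, consider the collisions with $|p-p_0|>\ell$, $|p_*-p_0|\leq2w$ and $|\sigma\cdot z|\leq|z|/2$. The integral of $a$ over them is at least $c\rho N(\ell)$. Both $p'$ and $p'_*$ are at distance at least $|z|/2$ from $p_*$, and hence at distance more than $\ell/4$ from $p_0$. The integral of $a'$ over these collisions is therefore at most $CN(\ell/4)^2/\ell$. By (\ref{elem}),
\begin{align*}
N(\ell)\lesssim D/\rho+(w/\ell)N(\ell/4).
\end{align*}
Take $\ell=\rho^{-1/3}+\rho^{1/6}w$. If $\rho$ exceeds an absolute constant $\rho_0\geq1$, we can apply this inequality six times. We find that the mass outside the ball of radius $\ell$ about $p_0$ is at most
\begin{align*}
N(\ell)/\ell\lesssim D/(\rho\ell)+\rho(w/\ell)^7\leq\rho^{-2/3}D+\rho^{-1/6}.
\end{align*}
So (\ref{Jball}) gives
\begin{align}\label{Jdense}
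J\lesssim\rho^{-1/6}D+\rho^{4/3}w^2+\rho^{1/3}\qquad(\rho\geq\rho_0).
\end{align}

\emph{Step 3: isotropy.} Let $e$ be a unit vector. Multiply the second inequality in (\ref{elem}), with $k=2$, by $|\sigma\cdot e|$ and integrate. In the term containing $a'$, exchange the primed and unprimed pairs. The result is
\begin{align}\label{iso}
\rho^2w\leq\int dp\,dp_*\,|z|ff_*\lesssim D+\int dp\,dp_*\,|z\cdot e|ff_* .
\end{align}
If $g\geq0$ has mass $\rho_g$ and normalised covariance matrix $V$, then $\det K[g]=\rho_g^4\det V$. Choosing $e$ to be an eigenvector for the least eigenvalue of $V$, we get
\begin{align}\label{cov}
\min_e\int dp\,dp_*\,|z\cdot e|gg_*\leq\sqrt2\,\rho_g^{4/3}(\det K[g])^{1/6}.
\end{align}

\emph{Step 4: a dichotomy.} Let $\lambda>0$ be a small parameter, to be fixed last. Constants that may depend on $\lambda$ are written $C'$. We call $\phi$ \emph{spread} if $K[\phi]\geq\lambda\,\mathrm{Id}$, and \emph{thin} otherwise.

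If $\phi$ is spread, then $K[f]\leq K[\phi]+C\,\mathrm{Id}\leq C'K[\phi]$ and $S^3\geq\lambda^3\int dp\,\phi$. With (\ref{phimass}), this gives
\begin{align}\label{spreadcase}
(\det K[f])^{1/3}+(1+\rho)^{1/3}\leq C'S .
\end{align}

Suppose that $\phi$ is thin, and let $E=\{|p|\leq1:\frac12\leq r\leq2\}$. On the rest of the unit ball $\phi\gtrsim1$. By (\ref{spread}), $E$ occupies at least half of the unit ball if $\lambda$ is small. Hence
\begin{align}\label{freq}
\int_Edp_*\,|z|f_*\gtrsim\jp{p}.
\end{align}
For $p_*\in E$, either $a\geq2a'$, in which case $a\lesssim\ee$, or $a$ is bounded by a multiple of the integrand of $J$. Integrating (\ref{freq}) against $f$ therefore gives
\begin{align}\label{thincase}
\rho\leq n\lesssim D+J .
\end{align}

\emph{Step 5: large densities.} Let $\rho\geq\rho_0$. We claim that
\begin{align}\label{wbound}
\rho^2w\leq C(D+\rho^{3/2})+C'\rho^{4/3}S^{1/2}.
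\end{align}
In the spread case, this follows from (\ref{iso}), (\ref{cov}) with $g=f$, and (\ref{spreadcase}). In the thin case, $|\phi-f|\leq2F$ shows that the last integral in (\ref{iso}) is at most $\int dp\,dp_*\,|z\cdot e|\phi\phi_*+Cn$. We then use (\ref{cov}) with $g=\phi$, followed by (\ref{thincase}) and (\ref{Jball}).

If $D\leq\rho^2$, then (\ref{wbound}) gives $\rho^{4/3}w^2\leq C(\rho^{-2/3}D+\rho^{1/3})+C'S$. Substituting in (\ref{Jdense}),
\begin{align}\label{Jfinal}
1+J\leq C(\rho^{-1/6}D+\rho^{1/3})+C'S .
\end{align}
If $D>\rho^2$, the same bound follows from $J\lesssim\rho^{3/2}$. The term $\rho^{1/3}$ is at most $C'S$ in the spread case, and at most $C\rho^{-2/3}(D+J)$ in the thin case. Hence (\ref{farineq}) holds for $\rho\geq\rho_1$, where $\rho_1$ depends on $\tau$ but not on $\lambda$.

\emph{Step 6: bounded densities.} Let $\rho\leq\rho_1$. Then $1+J\leq C_1$ by (\ref{Jball}), with $C_1$ independent of $\lambda$. The inequality (\ref{farineq}) follows from (\ref{spreadcase}) if $\phi$ is spread, and it is immediate if $D\geq C_1/\tau$. We show that the remaining case cannot occur when $\lambda$ is small.

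In that case $\rho$ and $D$ are bounded independently of $\lambda$, and so is $n$ by (\ref{thincase}). There is an affine function $y(p)=y_0+y_1\cdot p$ with $y_0^2+|y_1|^2=1$ and $\int dp\,\phi y^2<\lambda$. Let $P\geq1$. The mass of $\phi$ on $\{|y|>\lambda^{1/4}\}$ is at most $\lambda^{1/2}$, and its mass on $\{|p|>P\}$ is $O(1/P)$. If the remaining set is non-empty, then $|y_1|\gtrsim1/P$, so this set lies in a slab $B'$ of width $\ell\lesssim P\lambda^{1/4}$. By (\ref{freq}), (\ref{elem}) and the second bound in (\ref{sphere}),
\begin{align*}
\int_{B'}dp\,\phi\lesssim\ell+\int d\mu\,\one_{B'}(p)\,a\lesssim\ell+k\ell\rho^2+\frac D{\log k}\qquad(k\geq2).
\end{align*}
Choosing $P$ and $k$ large, and then $\lambda$ small, we get $\int dp\,\phi<c_0$. This contradicts (\ref{phimass}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:pointwise} for $\delta>\delta_0$]
Since $x\log_+(y/x)\leq\min(y,2\sqrt{xy})$, we have $\Lambda\lesssim J$. Moreover,
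\begin{align}\label{lowJ}
\int d\mu\,\one_{f_*\leq\A_*}\jp{p_*}|a'-a|\lesssim D+J .
\end{align}
Indeed, where $|\log(a/a')|\geq\jp{p_*}$ the integrand is at most $\ee$. Elsewhere it is at most $\jp{p_*}e^{\jp{p_*}}\min(a,a')$, and $a\leq AfG_*^2$, so it is bounded by a multiple of the integrand of $J$.

It follows that $\mathcal C\leq-WD+CJ+C\eps^{1-s}D$. Also $|\mathcal P|\lesssim1$, because $\hat f\leq\A$. Lemma \ref{lem:far}, with $\tau$ small, now gives (\ref{point1}). The bound (\ref{point2}) follows from (\ref{Sigma2}), (\ref{lowJ}) and the same lemma.
\end{proof}

\section{Fluid dynamics as the limit of DiPerna--Lions solutions}\label{sec:proof}

It remains to control the term $S/\eps$ in (\ref{point1}).

\begin{proof}[Proof of Proposition \ref{prop:main}]
Put
\begin{align*}
\eta=\HH(f^0|F(0))+\eps^4\leq2\eps^{3+\kappa},\qquad Y(t)=\frac1\eps\int_0^tdt'\int dq\,S .
\end{align*}
Extend $\mathsf K$ periodically in $q$. Multiply it by $\one_{[0,t]}$, and by a non-negative smooth cutoff in $q$ that equals one on a period cell. The divergence of the product consists of $\Sigma$, the values of $\int dp\,(1,p)\phi$ at times $0$ and $t$, and a term bounded by $C\tr\mathsf K$. By (\ref{tail}) and (\ref{high}),
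\begin{align*}
\int dp\,\jp{p}^2\phi\lesssim\eps^{-s}h+\eps^{10}.
\end{align*}
Since $\Sigma$ is integrable, (\ref{Serre}) shows that $Y$ is finite, and hence continuous. Together with (\ref{point2}), it gives, for almost every $t$,
\begin{align}\label{Ybound}
(\eps Y(t))^{3/4}\lesssim\eps^{-2s}\Big(\eta+\mathcal E(t)+\int_0^tdt'\,\mathcal E+\frac1\eps\int_0^tdt'\int dq\,\mathcal D+Y(t)\Big).
\end{align}

Now substitute (\ref{point1}) in (\ref{balance}). We have $\vartheta\delta\leq\eps^{-2}\vartheta\,(h+\eps^4)$ and $\int_0^Tdt\,\eps^{-2}\vartheta\lesssim1$. Since $Y$ is non-decreasing, Gr\"onwall's lemma gives
\begin{align}\label{Gronwall}
\mathcal E(t)+\frac1\eps\int_0^tdt'\int dq\,\mathcal D\lesssim\eta+Y(t)
\end{align}
for almost every $t$. Combining (\ref{Ybound}) and (\ref{Gronwall}), and using continuity,
\begin{align*}
Y(t)\leq C\eps^{-1-8s/3}\big(\eta+Y(t)\big)^{4/3}\qquad\text{for all }t\in[0,T].
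\end{align*}
If $Y(t)\leq\eta$, the right-hand side is at most $C\eps^{(\kappa-8s)/3}\eta$. Since $8s\leq\kappa/2$, this is less than $\eta/2$ for small $\eps$. As $Y(0)=0$, continuity forces $Y\leq\eta$ on $[0,T]$. Then (\ref{Gronwall}) and (\ref{equiv}) give (\ref{mainF}).

Finally,
\begin{align*}
H(f|M)=H(f|F)+(f-F)\log(F/M)+H(F|M).
\end{align*}
Applying (\ref{Young}) with $\tau=\log(F/M)=O(\eps\omega)$ gives $\HH(f|M)\leq2\HH(f|F)+C\eps^2$. This proves the first bound in (\ref{mainest}) for almost every $t$, and hence for every $t$ by weak continuity and lower semicontinuity. The second bound follows from (\ref{Young}) with $y=M$ and $\tau=\pm\eps\jp{p}^2$.
\end{proof}

\subsection{Discussion}\label{subsec:discussion}

The rates in (\ref{mainest}) cannot be improved in general. Let $F_1$ be the first Hilbert corrector from appendix \textbf{\ref{app}}. For fixed $t>0$, (\ref{mainF}) implies that
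\begin{align*}
\|f-M-\eps F_1\|_{L^1}\lesssim\eps^{(3+\kappa)/2}.
\end{align*}
Thus every DiPerna--Lions solution with data (\ref{data}) also displays the first-order correction due to viscosity and heat conduction.

The proof uses $F$ only through the bounds (\ref{Fbounds}). It therefore applies to any $F$ that satisfies them, with $\HH(f^0|F(0))$ in (\ref{data}) and (\ref{mainF}). For instance, omitting the initial layer gives the same stability statement around data prepared by the Hilbert expansion.

The smallness of the data is used only in the final continuity argument, which needs $\eta^{1/3}$ to be small compared with $\eps$. The exponent has a heuristic meaning. A deviation of order one with relative entropy $\eta$ fills a volume of order $\eta$. If $\eta\ll\eps^3$, most particles leave that volume before they collide. We do not claim that the limit fails for larger $\eta$, but our argument gives no information there.

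\section{Conclusion}

We have derived the compressible Euler equations from the three-dimensional hard-sphere Boltzmann equation in the class of DiPerna--Lions solutions, for smooth flows of any amplitude and for data within $\eps^{3+\kappa}$ of the local Maxwellian in relative entropy. Following the choice of hydrodynamic variables in \cite{Chong}, we localised a generalised entropy instead of the energy, which removed the cubic flux (section \textbf{\ref{sec:functional}}). The resulting defect in the $H$-theorem was bounded by the entropy production and a moment determinant (section \textbf{\ref{sec:pointwise}}). The determinant was controlled using the local conservation of mass and momentum (section \textbf{\ref{sec:proof}}). Whether the limit holds whenever the initial relative entropy tends to zero remains open.

\begin{appendices}

\section{Proof of Lemma \ref{lem:F}}\label{app}

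The construction is standard \cite{Caflisch,GJJ}, and pointwise bounds of the kind we need are discussed in \cite{JLT}. We include the argument for completeness. Write $\mathcal Lg=Q(M,g)+Q(g,M)$. Call $g$ \emph{microscopic} if $\int dp\,(1,p,|p|^2)g=0$. We shall use repeatedly that $|Q(g_1,g_2)|\lesssim\jp{p}M^\theta$ if $|g_1|,|g_2|\leq M^\theta$ and $\theta>0$.

\emph{The linear semigroup.} Let $0<\beta<1/2$. We claim that if $g$ is microscopic and $|g|\leq M^{1-\beta}$, then
\begin{align}\label{semigroup}
|e^{\tau\mathcal L}g|\lesssim e^{-c\tau}M^{1-\beta}\qquad(\tau\geq0).
\end{align}
By scaling we may take $M$ to be the standard Maxwellian. The function $u=M^{-1/2}e^{\tau\mathcal L}g$ solves $\partial_\tau u=-\nu u+\mathsf ku$, where $\nu(p)\geq\nu_0>0$ and $\mathsf k$ is an integral operator. By (\ref{gap}), $\|u\|_{L^2}\lesssim e^{-c\tau}$. Let $\varpi=e^{\theta|p|^2}$ with $\theta=1/4-\beta/2$. Since $\theta<1/4$, the kernel of $\mathsf k$ satisfies (\cite{Guo}, Lemma 3)
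\begin{align*}
\int d\tilde p\,|\mathsf k(p,\tilde p)|\frac{\varpi(p)}{\varpi(\tilde p)}\lesssim\frac1{\jp{p}},\qquad\int d\tilde p\,|\mathsf k(p,\tilde p)|^2\lesssim1 .
\end{align*}
Using the first bound for large $p$ and the second for bounded $p$, we get
\begin{align*}
\|\varpi\,\mathsf ku\|_{L^\infty}\leq\tfrac12\nu_0\|\varpi u\|_{L^\infty}+C\|u\|_{L^2}.
\end{align*}
Duhamel's formula and Gr\"onwall's lemma now give (\ref{semigroup}).

Call $g(t,q,p)$ \emph{admissible} if each of its $(t,q)$-derivatives is $O(M^{1-\beta})$ for every $\beta>0$. This class is preserved by $\T$ and by $Q$. On microscopic functions it is also preserved by $\mathcal L^{-1}=-\int_0^\infty d\tau\,e^{\tau\mathcal L}$. Indeed, differentiating in $(t,q)$ only adds source terms $Q(\partial M,\cdot)+Q(\cdot,\partial M)$, which are microscopic. For the same reason, the $q$-derivatives of $e^{\tau\mathcal L}g$ obey (\ref{semigroup}) when $g$ is admissible and microscopic.

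\emph{The expansion.} The equations (\ref{Euler}) say that $\T M$ is microscopic. Put $F_1=\mathcal L^{-1}\T M+M\psi_1$, where $\psi_1(t,q,\cdot)$ is a collision invariant. The condition that $\T F_1$ be microscopic is a linear symmetric hyperbolic system with smooth coefficients for the five components of $\psi_1$. We solve it on $[0,T]$ with $\psi_1(0)=0$. Then we put
\begin{align*}
F_2=\mathcal L^{-1}\big(\T F_1-Q(F_1)\big),\qquad F_{\mathrm{in}}(\tau)=-e^{\tau\mathcal L_0}(F_1+\eps F_2)\big|_{t=0},
\end{align*}
where $\mathcal L_0$ is $\mathcal L$ at $t=0$. Let $\xi$ be smooth, equal to one on $[0,1/2]$ and zero on $[1,\infty)$. Define
\begin{align*}
\tilde F=M+\eps F_1+\eps^2F_2+\eps\,\xi(t/\sqrt\eps)F_{\mathrm{in}}(t/\eps),\qquad F=M+\one_{|p|\leq L}(\tilde F-M).
\end{align*}
Then $F(0)=M(0)$.

For $t\leq\sqrt\eps$ and small $\eps$ we have $M(0)^{1-\beta}\lesssim M(t)^{1-2\beta}$ and $|M(t)-M(0)|\lesssim tM(t)^{1-\beta}$. Hence, for each fixed $\beta>0$,
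\begin{align}\label{Ftilde}
|\tilde F-M|\lesssim\eps M^{1-\beta},\qquad|\T(\tilde F-M)|\lesssim M^{1-\beta}.
\end{align}
If $\beta$ is small enough, $M^{-\beta}\lesssim\omega$ on $\{|p|\leq L\}$. This gives the first two bounds in (\ref{Fbounds}).

In $\T\tilde F-Q(\tilde F)/\eps$, the terms without $F_{\mathrm{in}}$ cancel at orders $1$ and $\eps$, leaving $O(\eps^2M^{3/4})$. The terms of order one that contain $F_{\mathrm{in}}$ combine to $\xi(\mathcal L_0-\mathcal L)F_{\mathrm{in}}=O(te^{-ct/\eps}M^{3/4})$. The other terms that contain $F_{\mathrm{in}}$ are $O(\eps e^{-ct/\eps}M^{3/4})$, except for the one with the derivative of $\xi$, which is $O(e^{-c/\sqrt\eps}M^{3/4})$. After reducing $c$, the residual of $\tilde F$ is therefore $O(\vartheta M^{3/4})$.

Finally, $M^{1/8}\lesssim\eps^{10}$ on $\{|p|>L\}$. By (\ref{Ftilde}) with $\beta=1/8$, both $F-\tilde F$ and $\T(F-\tilde F)$ are $O(\eps^{10}M^{3/4})$. Replacing $\tilde F$ by $F$ thus changes the residual by $O(\eps^9\jp{p}M^{3/4})$. This proves the last bound in (\ref{Fbounds}). \qed

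\end{appendices}

\end{document}
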